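# Bowen's entropy-conjugacy conjecture is false: the complete invariant and the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowen conjectured in 1973 that mixing shifts of finite type with equal entropy are entropy-conjugate. Boyle, Buzzi and McGoff proved this when the left ideal classes agree. We prove that their hypothesis is necessary. This classifies mixing shifts of finite type up to entropy-conjugacy and disproves the conjecture, already for $2\times2$ matrices. The failure is sharp: the conjecture becomes true when the exponential smallness required of the discarded sets is replaced by any subexponential rate. We also prove that entropy-conjugacy is an equivalence relation on compact systems of finite positive entropy, and we extend the classification to irreducible sofic shifts.

## 1. Introduction

A *system* is a homeomorphism of a compact metrizable space $X$. Bowen [Bo] defined an entropy $h(E)$ for arbitrary subsets $E\subset X$, recalled in §2. Call $E$ *small* if $h(E)<h(X)$. Two systems $X,Y$ are *entropy-conjugate* if there are forward-invariant Borel sets $X'\subset X$ and $Y'\subset Y$, with small complements, and an equivariant homeomorphism $X'\to Y'$.

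Bowen proved that entropy-conjugate systems have equal entropy. He conjectured the converse for mixing shifts of finite type (SFTs). All SFTs and sofic shifts below have positive entropy.

### Previous results

Let $X_A$ be the edge shift of a primitive matrix $A$, with Perron eigenvalue $\lambda$ and positive left eigenvector $l$. Put
$$\mathcal M(A)=\sum_i\mathbb Z[1/\lambda]\,l_i\subset\mathbb R .$$
After rescaling $l$, this is an ideal of $\mathbb Z[1/\lambda]$. Its class $\mathcal J(X_A)$ is the *left ideal class*, a conjugacy invariant [BMT]. For matrices with the same $\lambda$, we have $\mathcal J(X_A)=\mathcal J(X_B)$ exactly when $\mathcal M(B)=c\,\mathcal M(A)$ for some real $c>0$.

To my knowledge, the best previous result on the conjecture is the following.

**Theorem (Boyle–Buzzi–McGoff [BBM]).** *Mixing SFTs with the same entropy and the same left ideal class are entropy-conjugate.*

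That paper leaves open both the conjecture and the transitivity of entropy-conjugacy. Related results concern other discarded sets.

- Mixing SFTs of equal entropy are topologically conjugate on their doubly transitive points [AM].
- They are Borel conjugate on their aperiodic points [Ho, BBG].
- Salo [Sa] proved that a topological conjugacy between their aperiodic parts extends to the whole shifts. He asked how much must be removed to make entropy a complete invariant [Sa, Question 1].

### New results

**Theorem A.** *Two mixing SFTs are entropy-conjugate if and only if they have the same entropy and the same left ideal class.*

The new part is the necessity of equal ideal classes.

**Counterexample to Bowen's conjecture.** *The edge shifts of*
$$A=\begin{pmatrix}6&1\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}4&3\\3&2\end{pmatrix}$$
*are mixing and have equal entropy, but they are not entropy-conjugate.*

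*Proof.* Both matrices are primitive with characteristic polynomial $x^2-6x-1$. So $\lambda=3+\sqrt{10}$ and $\mathbb Z[1/\lambda]=\mathbb Z[\sqrt{10}]$. Left eigenvectors are $(\lambda,1)$ and $(3,\sqrt{10}-1)$. The first generates the unit ideal. The second generates the kernel of the homomorphism $\mathbb Z[\sqrt{10}]\to\mathbb F_3$ sending $\sqrt{10}$ to $1$. This ideal has index $3$. It is not principal, since $a^2-10b^2=\pm3$ is impossible modulo $5$. Apply Theorem A. ∎

By a remark in [BBM, §2], it follows that some mixing SFT is not entropy-conjugate to its own inverse.

The next theorem locates exactly where the conjecture fails. Let $X$ be a mixing SFT of entropy $\log\lambda$, and let $g:\mathbb N\to[1,\infty)$ be any function. Call $E\subset X$ *$g$-null* if, for every $\varepsilon>0$, it can be covered by cylinders $[w]=\{x:x[0,|w|)=w\}$ with
$$\sum_w g(|w|)\lambda^{-|w|}<\varepsilon .$$
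The small sets are exactly those that are $g$-null for some $g(n)=e^{\delta n}$ with $\delta>0$. Say that $X$ and $Y$ are *conjugate off $g$-null sets* if they have topologically conjugate invariant Borel subsets with $g$-null complements.

**Theorem B.** *Let $X,Y$ be mixing SFTs of equal entropy.*

1. *If $\liminf\frac1n\log g(n)>0$ and $X,Y$ are conjugate off $g$-null sets, then $\mathcal J(X)=\mathcal J(Y)$.*
2. *If $\liminf\frac1n\log g(n)=0$, then $X,Y$ are conjugate off $g$-null sets.*

This answers Salo's question on the scale of $g$-null sets: entropy is a complete invariant if and only if $\liminf\frac1n\log g(n)=0$.

**Theorem C.** *Entropy-conjugacy is an equivalence relation on systems of finite positive entropy.*

**Corollary D.** *Two irreducible sofic shifts are entropy-conjugate if and only if their left Fischer covers have the same entropy, the same period $p$, and the same left ideal class for $\sigma^p$ restricted to a cyclic class.*

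## 2. Preliminaries

**Bowen's entropy.** Let $(X,f)$ be a system and $\mathcal U$ a finite open cover. A $\mathcal U$-string $w=U_0\cdots U_{n-1}$ has length $|w|=n$ and defines the open set $[w]=\bigcap_i f^{-i}U_i$. For a set $F$ of nonempty strings, write
$$[F]=\bigcup_{w\in F}[w],\qquad \|F\|_s=\sum_{w\in F}e^{-s|w|}.$$
Then $h_{\mathcal U}(E)$ is the infimum of the $s>0$ for which $E$ has covers $[F]$ with $\|F\|_s$ arbitrarily small, and $h(E)=\sup_{\mathcal U}h_{\mathcal U}(E)$. We use these facts from [Bo]:

- $h(X)$ is the topological entropy;
- $h(fE)=h(E)$ and $h(\bigcup_n E_n)=\sup_n h(E_n)$;
- replacing $f$ by $f^p$, for $p\ge1$, multiplies $h(E)$ by $p$.

In a subshift, it suffices to use the cover by one-symbol cylinders, whose strings are words. Indeed, every open cover is refined by the cylinders on some $[-k,k]$, and a cylinder on $[0,n)$ splits into boundedly many cylinders on $[-k,n+k)$. The same observation shows that sliding block codes between shifts of equal entropy send $g$-null sets to $g$-null sets. This includes all powers of $\sigma$. Countable unions of $g$-null sets are also $g$-null.

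**Parry measure.** Write $i(w)$ and $t(w)$ for the initial and terminal vertices of a path $w$. Let $A$ be irreducible, with positive left and right eigenvectors $l,r$ normalized by $l\cdot r=1$. The unique measure of maximal entropy on $X_A$ is the Markov measure [Pa]
$$\mu[w]=l_{i(w)}\lambda^{-|w|}r_{t(w)}.$$
There is a constant $C$ such that, whenever $uw$ is a path (with $u$ possibly empty),
$$C^{-1}\lambda^{-|w|}\le\frac{\mu[uw]}{\mu[u]}\le C\lambda^{-|w|}.\tag{1}$$
In particular, small sets are $\mu$-null.

**Two reductions.** Let $\varphi:X'\to Y'$ be an entropy-conjugacy between irreducible SFTs with Parry measures $\mu,\nu$. Replace $X'$ and $Y'$ by $\bigcap_{n\ge0}\sigma^nX'$ and $\bigcap_{n\ge0}\sigma^nY'$. These sets correspond under $\varphi$ and have small complements. So we may assume $\sigma X'=X'$ and $\sigma Y'=Y'$.

Since $\mu(X')=1$, the measure $\varphi_*\mu$ is invariant and isomorphic to $\mu$. Hence $h(Y)\ge h(X)$, with equality by symmetry. Uniqueness of the measure of maximal entropy gives
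$$\varphi_*\mu=\nu.\tag{2}$$

## 3. Proof of Theorem A

Let $X=X_A$ and $Y=X_B$ be mixing, and let $\varphi:X'\to Y'$ be as above. Let $\log\lambda$ be the common entropy. Fix $s,t$ with
$$\max\{h(X\setminus X'),\,h(Y\setminus Y')\}<s<t<\log\lambda,$$
and put $\theta=e^{s-t}<1$.

The group $\mathcal M(A)$ is generated by the masses of compact open subsets of a stable set. However, $\varphi$ need not be uniformly continuous, so we cannot assume that it respects stable sets. We will find one stable set that it does respect, and show that there it multiplies all masses by a single constant.

Call $G\subset X$ a *future set* if membership of $z$ in $G$ depends only on $z[0,\infty)$. If $G\subset X'$ is compact, then $\varphi$ is uniformly continuous on $G$. So $G$ has a *coding radius* $R$: if $z,z'\in G$ agree on $[-R,R]$, then $\varphi(z)_0=\varphi(z')_0$.

### 3.1. An orbit far from both discarded sets

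The first lemma is a version of Miller's avoidance lemma [Mi]. Its proof is a counting argument of the kind used in [Ro].

**Lemma 1.** *There is $\eta>0$ such that, whenever $\|F\|_t<\eta$, some point of $X$ contains no word of $F$.*

*Proof.* Put $\kappa=e^t/\lambda<1$ and $\eta=(1-\kappa)/C$. Let $a_n$ be the $\mu$-probability that $z[0,n)$ contains no word of $F$, so $a_0=1$. We show by induction that $a_{n+1}\ge\kappa a_n$.

If $z[0,n)$ avoids $F$ but $z[0,n+1)$ does not, then the latter ends with some $w\in F$, preceded by a word avoiding $F$. By the induction hypothesis, $a_{n+1-|w|}\le\kappa^{-|w|}a_n$. So (1) gives
$$a_{n+1}\ge a_n-C\sum_{w\in F,\ |w|\le n+1}a_{n+1-|w|}\lambda^{-|w|}\ge a_n(1-C\|F\|_t)\ge\kappa a_n.$$
Thus arbitrarily long paths avoid $F$, and compactness finishes the proof. ∎

**Lemma 2.** *For every $\varepsilon>0$ there are a compact future set $G\subset X'$ with $\mu(G)>1-\varepsilon$, and a set of words $F$ with $\|F\|_t<\varepsilon$, such that every $z\notin[F]$ satisfies*
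$$z\in G\qquad\text{and}\qquad\mu\big(X\setminus G\,\big|\,[z[0,n)]\big)\le\theta^n\quad\text{for all }n\ge1.$$

*Proof.* Cover $X\setminus X'$ by $[F_0]$, where $F_0$ is a set of paths with $\|F_0\|_s$ as small as we wish. Put $G=X\setminus[F_0]$. Then $\mu(X\setminus G)\le C\|F_0\|_s$. For nonempty paths $u$, define
$$\omega(u)=\sum_{w\in F_0,\ u\text{ a prefix of }w}\frac{\mu[w]}{\mu[u]},\qquad F=\{u:\omega(u)>\theta^{|u|}\}.$$
The term $w=u$ is allowed, so $F_0\subset F$. By (1),
$$\|F\|_t\le\sum_u e^{-s|u|}\omega(u)\le C\sum_{w\in F_0}\sum_{k=1}^{|w|}e^{-sk}\lambda^{-(|w|-k)}\le\frac{C\,\|F_0\|_s}{1-e^s/\lambda}.$$

Let $z\notin[F]$. Then $z\in G$. Since no prefix of $z[0,n)$ is in $F_0$, every point of $[z[0,n)]\setminus G$ begins with a word of $F_0$ extending $z[0,n)$. The conditional probability is therefore at most $\omega(z[0,n))\le\theta^n$. ∎

**Lemma 3.** *There are compact future sets $G_X\subset X'$ and $G_Y\subset Y'$, and a point $x\in X'$, such that for all integers $j<L$,*
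$$\sigma^jx\in G_X,\qquad\mu\big(X\setminus G_X\,\big|\,[x[j,L)]\big)\le\theta^{L-j},\tag{3}$$
*and the same holds for $y=\varphi(x)$, $G_Y$ and $\nu$.*

*Proof.* Take $(G_X,F_X)$ from Lemma 2 with $\|F_X\|_t<\eta/2$. Let $K$ be the subshift of points of $X$ containing no word of $F_X$. Then $K\subset G_X\subset X'$, and $\varphi|_K$ is a conjugacy onto a subshift of $Y$. So for some $R_0$, the word $\varphi(z)[-R_0,R_0]$ determines $z_0$ for $z\in K$.

Let $a$ be the size of the alphabet of $X$. Now apply Lemma 2 in $Y$ to get $(G_Y,F_Y)$ with $\|F_Y\|_t<a^{-2R_0}\eta/2$. Put
$$\widetilde F=\{z[0,n):\ z\in K,\ n\ge1,\ \varphi(z)[0,n)\in F_Y\}.$$
Each word of $F_Y$ contributes at most $a^{2R_0}$ words of the same length. Hence $\|\widetilde F\|_t<\eta/2$.

By Lemma 1, some $x\in X$ contains no word of $F_X\cup\widetilde F$. Then $x\in K$, and $\varphi(x)$ contains no word of $F_Y$. The conclusion of Lemma 2 applies to every shift of $x$ and of $\varphi(x)$. ∎

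Fix these objects. Let $R$ be a coding radius both for $\varphi$ on $G_X$ and for $\varphi^{-1}$ on $G_Y$.

### 3.2. The stable set of this orbit

Let $W_N(x)=\{z\in X:z[N,\infty)=x[N,\infty)\}$. If $z\in W_N(x)$, then $\sigma^jz\in G_X$ for all $j\ge N$, because $G_X$ is a future set. Hence $W_N(x)\subset X'$, and likewise $W_N(y)\subset Y'$. The choice of $R$ gives
$$\varphi(W_N(x))\subset W_{N+R}(y),\qquad\varphi^{-1}(W_N(y))\subset W_{N+R}(x).\tag{4}$$

A *piece* at $x$ is a nonempty relatively clopen subset of some $W_N(x)$. Note that $W_N(x)$ is clopen in $W_{N+1}(x)$. If $P$ is clopen in $W_N(x)$, then $\varphi(P)$ is the preimage of $P$ under the continuous map $\varphi^{-1}:W_{N+R}(y)\to W_{N+2R}(x)$. So it is a piece at $y$. By symmetry, *$\varphi$ induces a bijection from the pieces at $x$ to the pieces at $y$.*

For all large $N$, a piece $P$ has the form
$$P=\{z:\ z[-N,N)\in\mathcal P,\ \ z[N,\infty)=x[N,\infty)\},$$
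where $\mathcal P$ is a set of paths of length $2N$ ending at $i(x_N)$. Call such an $N$ a *level* of $P$, and put
$$m_X(P)=\lambda^{-N}\sum_{u\in\mathcal P}l_{i(u)}.$$
For $L\ge N$, let $P[L]$ be the set of points that agree with a point of $P$ on $(-\infty,L)$. That is,
$$P[L]=\{z:\ z[-N,N)\in\mathcal P,\ \ z[N,L)=x[N,L)\}.$$
These sets are clopen in $X$ and decrease to $P$. Moreover,
$$\mu(P[L])=m_X(P)\,\lambda^{-L}\,r_{i(x_L)}.\tag{5}$$
In particular, $m_X(P)$ does not depend on the level.

*The numbers $m_X(P)$ generate the additive group $\mathcal M(A)$.* They clearly lie in it. By primitivity, $\lambda^{-N}l_i$ is one of them for every $i$ and all large $N$. The relation $\lambda^{-n}l_j=\sum_iA_{ij}\lambda^{-n-1}l_i$ then gives the remaining generators. Define $m_Y$ in the same way for pieces at $y$.

### 3.3. Masses are multiplied by a constant

For a piece $P$ at $x$ and large $L$, set
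$$p_L(P)=\mu\big(\varphi^{-1}\big((\varphi P)[L]\big)\,\big|\,P[L]\big).$$

**Lemma 4.** *For any pieces $P,P'$ at $x$, we have $\liminf_L p_L(P)>0$ and $p_L(P)-p_L(P')\to0$. Consequently $p_L(P)/p_L(P')\to1$.*

*Proof.* Let $N$ be a level of $P$ and $P'$. Let $N'\ge N+R$ be a level of $\varphi P$ and $\varphi P'$.

The set $(\varphi P)[N']$ is a neighbourhood of $\varphi P$, the map $\varphi$ is continuous on $X'$, and the compact sets $P[L]$ decrease to $P$. So $\varphi(P[L]\cap X')\subset(\varphi P)[N']$ for large $L$. The same holds for $P'$. Thus, for large $L$,
$$p_L(P)=\mu(D_L\mid P[L]),\qquad p_L(P')=\mu(D_L\mid P'[L]),$$
with the same event
$$D_L=\{z\in X':\varphi(z)[N',L)=y[N',L)\}.$$

By the Markov property, the conditional law of $z[N,\infty)$ is the same given $P[L]$ as given $P'[L]$. Also, for every compact future set $G$ and $N\le j<L$,
$$\mu(\sigma^jz\notin G\mid P[L])=\mu\big(X\setminus G\,\big|\,[x[j,L)]\big).\tag{6}$$

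Fix $\varepsilon\in(0,1/2)$. Choose $M\ge\max(R,1)$ with $\sum_{n\ge M}\theta^n<\varepsilon$.

*Lower bound.* Condition on $P[L+M]$. By (3) and (6), with probability at least $1/2$ we have $\sigma^jz\in G_X$ for all $N\le j<L$. For such $z$ and $N'\le j<L$, the points $\sigma^jz$ and $\sigma^jx$ lie in $G_X$ and agree on $[-R,R]$. Hence $\varphi(z)_j=y_j$, and so $z\in D_L$. By (5),
$$p_L(P)\ge\frac12\,\frac{\mu(P[L+M])}{\mu(P[L])}\ge\frac{\lambda^{-M}\min_i r_i}{2\max_i r_i}.$$

*Comparison.* By Lemma 2, there is a compact future set $G_1\subset X'$ of measure so close to $1$ that
$$\mu(X\setminus G_1\mid[w])<\varepsilon/M\quad\text{for all paths $w$ with }|w|<M.$$
Let $R_1$ be a coding radius for $G_1$. Neither $G_1$ nor $R_1$ depends on $L$. Take $L$ large, with $L-M\ge N+R_1$.

Couple $z\sim\mu(\cdot\mid P[L])$ and $z'\sim\mu(\cdot\mid P'[L])$ so that $z[N,\infty)=z'[N,\infty)$. By (3) and (6), outside an event of probability at most $2\varepsilon$,
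$$\sigma^jz\in G_X\quad(N\le j\le L-M),\qquad\sigma^jz\in G_1\quad(L-M<j<L).$$
Since $G_X$ and $G_1$ are future sets, the same then holds for $z'$.

For $N'\le j\le L-M$, the points $z,z'$ agree on $[j-R,\infty)$. For $L-M<j<L$, they agree on $[j-R_1,\infty)$. In both cases $\varphi(z)_j=\varphi(z')_j$. So, outside the exceptional event, $z\in D_L$ if and only if $z'\in D_L$. Thus $|p_L(P)-p_L(P')|\le2\varepsilon$ for all large $L$. ∎

Define $q_L(Q)$ for pieces $Q$ at $y$ in the same way, using $\varphi^{-1}$. The conclusion of Lemma 3 is symmetric, so Lemma 4 also holds for $q_L$. By (2),
$$\mu(P[L])\,p_L(P)=\mu\big(P[L]\cap\varphi^{-1}((\varphi P)[L])\big)=\nu((\varphi P)[L])\,q_L(\varphi P).$$
Write $r^A,r^B$ for the two right eigenvectors. Substituting (5) gives
$$\frac{m_Y(\varphi P)}{m_X(P)}=\frac{r^A_{i(x_L)}}{r^B_{i(y_L)}}\cdot\frac{p_L(P)}{q_L(\varphi P)}.$$
Divide by the same identity for $P'$ and let $L\to\infty$. By Lemma 4, the ratio $m_Y(\varphi P)/m_X(P)$ is a constant $c>0$ independent of $P$.

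Since $\varphi$ is a bijection on pieces, $\mathcal M(B)=c\,\mathcal M(A)$. Hence $\mathcal J(X)=\mathcal J(Y)$. The converse implication is the theorem of [BBM]. This proves Theorem A. ∎

## 4. Proof of Theorem B

If $\liminf\frac1n\log g(n)>0$, then $g$-null sets are small, so part 1 follows from Theorem A. From now on assume $\liminf\frac1n\log g(n)=0$.

We use markers and fillers, in the tradition of [KS]. The difficulty is continuity at points whose past contains no marker, because the set of these points is not $g$-null. We handle it by letting each long gap between markers exchange information with short gaps to its right.

### 4.1. Reduction to a shift and its reversal

The reduction follows a remark in [BBM]. A factor map is *left-closing* if it is injective on each stable set, and *right-closing* if it is injective on each unstable set. It is *almost invertible* if every doubly transitive point has exactly one preimage. We use two known facts.

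**(F1)** [AM; LM, §9.3] Two mixing SFTs of equal entropy have a common mixing SFT extension by almost invertible factor maps, the first left-closing and the second right-closing.

**(F2)** [BBM, §3] Let $\pi:Z\to X$ be a left-closing almost invertible factor map of mixing SFTs. There is a word $w_0$ of $Z$ such that $\pi^{-1}(\pi z)=\{z\}$ whenever $w_0$ occurs infinitely often in $z[0,\infty)$.

By compactness, $\pi$ is a homeomorphism from any set of such points onto its image.

Let a star denote reversal of sequences, words and graphs. Apply (F1) to $X$ and $Y^*$, and reverse the second map. We obtain left-closing almost invertible maps
$$\pi_1:Z\to X,\qquad\pi_2:Z^*\to Y.$$
Lengthening words if necessary, choose $w_0$ so that (F2) holds with $w_0$ for $\pi_1$ and with $w_0^*$ for $\pi_2$.

We next recode $Z$ by a standard marker argument. Present $Z$ as an edge shift and fix a vertex. Take distinct first-return loops $\alpha,\beta$ at that vertex, and a loop $\gamma$ there containing $w_0$. For $N\ge|\gamma|+2$, put
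$$u=\alpha^N\beta\gamma\alpha\beta\beta,\qquad v=\alpha^N\beta\gamma\beta\alpha\beta.$$
These loops have equal length. As words in first-return loops, both end in $\beta$ and contain $\alpha^N$ only as a prefix. So distinct occurrences of $u$ or $v$ never overlap.

Replacing each $v$ by $u$, and recording which word was there, is therefore a conjugacy. Its image consists of the points avoiding $v$, with each occurrence of $u$ given one of two colours. This image is an edge shift: in the graph whose edges are the paths of length $|u|$, delete the edge $v$, double the edge $u$, and discard everything that lies on no bi-infinite path.

We may thus assume that $Z$ is the edge shift of a primitive graph $\Gamma$ with an edge $\mathsf e$ such that:

- $\mathsf e$ is not a self-loop, and it has a parallel edge;
- each occurrence of $\mathsf e$ forces a nearby occurrence of $w_0$ in the original presentation.

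The graph $\Gamma_0=\Gamma\setminus\{\mathsf e\}$ is then primitive with at least two vertices, so its spectral radius $\rho$ exceeds $1$. The shift $Z^*$ is the edge shift of $\Gamma^*$.

Call occurrences of $\mathsf e$ *markers*, and call maximal marker-free stretches *gaps*. It suffices to find conjugate invariant Borel subsets of $Z$ and $Z^*$, with $g$-null complements, whose points all have infinitely many markers in the future. Indeed, $\pi_1$ and $\pi_2$ map such sets homeomorphically onto invariant Borel sets. The complements of the images lie in the images of the complements, so they are $g$-null.

### 4.2. Recoding a gap with the help of extra digits

Let $\Lambda_\ell$ be the set of paths of length $\ell$ in $\Gamma_0$ from $t(\mathsf e)$ to $i(\mathsf e)$. Let $\Lambda_\infty$ be the compact space of left-infinite paths in $\Gamma_0$ ending at $i(\mathsf e)$. Define $\Lambda^*_\ell$ and $\Lambda^*_\infty$ by the same rules from $\Gamma^*$. For finite $\ell$, reversal gives $|\Lambda_\ell|=|\Lambda_\ell^*|$.

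Fix $\ell_0$ with $|\Lambda_\ell|\ge2$ for all $\ell\ge\ell_0$. Put $b=|\Lambda_{\ell_0}|$, and identify both $\Lambda_{\ell_0}$ and $\Lambda^*_{\ell_0}$ with the set of *digits* $D=\{0,\dots,b-1\}$.

Partition the positive integers into the sets $N_a=\{n:n\equiv2^{a-1}\bmod 2^a\}$, for $a\ge1$. Let $I$ be the set of transcendental numbers in $(0,1)$. Let $\Delta\subset D^{\mathbb N}$ consist of the sequences $d$ such that every $d|_{N_a}$ is the base-$b$ expansion of a number in $I$. The set $\Delta$ is dense and Borel, and it has full uniform Bernoulli measure.

Base-$b$ expansion gives two homeomorphisms. Reading the subsequences $d|_{N_a}$ identifies $\Delta$ with $I^{\mathbb N}$. Reading the whole sequence identifies $\Delta$ with a set $T\subset[0,1]$. They carry Bernoulli measure to product Lebesgue measure and to Lebesgue measure, respectively.

Let $\Omega$ be the disjoint union of $\Lambda_\infty\times\Delta$ and all the finite sets $\Lambda_\ell\times D^m$, with $\ell\ge1$ and $m\ge0$. For $\omega=(\xi,d)\in\Lambda_\infty\times\Delta$, write $\omega_n\to\omega$ if:

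- both lengths of $\omega_n$, which may be infinite, tend to infinity; and
- for each $k$, the last $k$ edges and first $k$ digits of $\omega_n$ eventually agree with those of $\omega$.

Define $\Omega^*$ in the same way.

**Lemma 5.** *There is a bijection $\Theta:\Omega\to\Omega^*$, preserving both lengths, such that for $\omega\in\Lambda_\infty\times\Delta$ we have $\omega_n\to\omega$ if and only if $\Theta\omega_n\to\Theta\omega$.*

*Proof.* *The infinite part.* Let $l^0$ be a positive left eigenvector for $\Gamma_0$, and let $w$ be a path in $\Gamma_0$ ending at $i(\mathsf e)$. By the Perron–Frobenius theorem, the proportion of paths in $\Lambda_\ell$ that end with $w$ tends to
$$p(w)=\rho^{-|w|}\,l^0_{i(w)}/l^0_{i(\mathsf e)}.$$
These positive algebraic numbers define a probability measure $p$ on $\Lambda_\infty$.

We now use interval subdivision, as in arithmetic coding. For each such $w$, including the empty path, cut $(0,1)$ at algebraic points into open intervals $J(cw)$ of lengths $p(cw)/p(w)$. Here $c$ ranges over the edges of $\Gamma_0$ that can precede $w$. Given $\xi=\cdots\xi_2\xi_1\in\Lambda_\infty$ and $(t_a)\in I^{\mathbb N}$, let $t'_a$ be the image of $t_a$ under the increasing affine bijection
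$$(0,1)\to J(\xi_a\cdots\xi_1).$$

This defines a homeomorphism $\Lambda_\infty\times I^{\mathbb N}\to I^{\mathbb N}$. Indeed, the affine maps and their inverses preserve transcendence. The inverse map recovers $\xi_1,t_1,\xi_2,t_2,\dots$ in turn, and it is continuous because no $t'_a$ is a cut point. Under the product of $p$ and Lebesgue measures, each $t'_a$ is uniform given $t'_1,\dots,t'_{a-1}$.

We therefore obtain a homeomorphism $H:\Lambda_\infty\times\Delta\to T$ that carries $p\times\text{Bernoulli}$ to Lebesgue measure. The same construction gives $H^*:\Lambda^*_\infty\times\Delta\to T$. Put $\Theta=(H^*)^{-1}H$ on the infinite part.

*The finite parts.* For each $\omega\in\Lambda_\ell\times D^m$, choose an extension $\widehat\omega\in\Lambda_\infty\times\Delta$, prolonging the path to the left and the digits to the right. Put $H(\omega)=H(\widehat\omega)$. Do the same in $\Omega^*$. Sort $\Lambda_\ell\times D^m$ by $H$ and $\Lambda^*_\ell\times D^m$ by $H^*$, breaking ties arbitrarily. Let $\Theta$ match the two lists in order.

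Let $\omega$ be uniform in $\Lambda_\ell\times D^m$, and let $\min(\ell,m)\to\infty$. The law of $\widehat\omega$ converges on cylinders, hence weakly, to $p\times\text{Bernoulli}$. All these measures are carried by $\Lambda_\infty\times\Delta$, so they also converge weakly on that subspace. Hence the law of $H(\omega)$ converges weakly to Lebesgue measure, and its distribution function converges uniformly.

It follows that the $j$-th value in the sorted list is $j/(|\Lambda_\ell|b^m)+o(1)$, uniformly in $j$. The same holds for $H^*$. Therefore
$$\max_{\omega\in\Lambda_\ell\times D^m}|H^*(\Theta\omega)-H(\omega)|\to0\quad\text{as }\min(\ell,m)\to\infty.$$

If $\omega_n\to\omega$, then $H(\omega_n)\to H(\omega)$, and so $H^*(\Theta\omega_n)\to H^*(\Theta\omega)$. Since $H^*$ is a homeomorphism from $\Lambda_\infty^*\times\Delta$ onto $T$, and the lengths tend to infinity, $\Theta\omega_n\to\Theta\omega$. The converse is symmetric. ∎

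### 4.3. The supply of digits and the discarded set

For $k>\ell_0$, a *site of type $k$* is an occurrence of a word $\mathsf e\,u\,\mathsf e\,u'\,\mathsf e$ with $u\in\Lambda_{\ell_0}$ and $u'\in\Lambda_k$. Its *digit* is $u$. Sites in $Z^*$ are defined in the same way. The positions and types of sites depend only on the marker positions.

Fix $k$. By primitivity, a block of a suitable fixed length contains a site of type $k$ with conditional Parry probability bounded below, whatever precedes the block. Chernoff's bound then gives $c_k>0$ such that, in both $Z$ and $Z^*$ and for all large $L$,
$$\Pr\big(\text{fewer than $c_kL$ sites of type $k$ start in }[0,L)\big)\le\exp(-c_kL).\tag{7}$$

Using $\liminf\frac1n\log g(n)=0$, choose integers $n_k$ as follows. The numbers $L_k=\lfloor n_k/2\rfloor$ are strictly increasing, are at least $\ell_0+k+3$, and satisfy (7). In addition,
$$g(n_k)\,\delta_k\le\frac1k,\qquad\text{where }\ \delta_k=\exp(-c_kL_k)+2^{-\lfloor c_kL_k/2^k\rfloor}.\tag{8}$$

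The *list* of a point $z$ consists of the sites of type $k$ starting in $[0,L_k)$, for all $k>\ell_0$. Order it first by type and then by position. Let $d(z)$ be the finite or infinite sequence of its digits.

Let $Z'$ be the set of $z\in Z$ such that:

- $z$ has infinitely many markers in the future; and
- if $z$ has a leftmost marker, at position $i$, then $d(\sigma^iz)\in\Delta$.

Define $(Z^*)'$ in the same way. These are invariant Borel sets.

**Lemma 6.** *The complements of $Z'$ and $(Z^*)'$ are $g$-null.*

*Proof.* For $a\ge1$ and $\zeta\in D^{N_a}$, let $E_{a,\zeta}$ be the set of $z$ such that $d(z)_j=\zeta_j$ for every $j\in N_a$ at which $d(z)$ is defined.

The set $Z\setminus Z'$ is covered by the shifts of the sets $E_{a,\zeta}$ in which $\zeta$ is an expansion of an algebraic number. Finite lists are covered by the eventually zero $\zeta$. This family is countable, so it suffices to show that each $E_{a,\zeta}$ is $g$-null.

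Let $k>\max(a,\ell_0)$. The listed sites of types at most $k$ lie inside $[0,n_k)$. By (7), there are at least $c_kL_k$ of them, except with probability at most $\exp(-c_kL_k)$. When there are that many, at least $\lfloor c_kL_k/2^k\rfloor$ have their index in $N_a$.

Given the marker positions in $[0,n_k)$, the digits of these sites are independent and uniform, since changing them does not change the Parry measure of a cylinder. So the cylinders of length $n_k$ that meet $E_{a,\zeta}$ have total measure at most $\delta_k$. By (1) and (8), the sum of $g(n_k)\lambda^{-n_k}$ over these cylinders is at most $C/k$. Let $k\to\infty$. The proof for $Z^*$ is identical. ∎

### 4.4. The conjugacy

Consider a marker at position $i$, preceded by a gap of length $\ell\le\infty$. For each $k$ with $L_k\le\ell$, this marker *owns* the sites of type $k$ starting in $[i,i+L_k)$.

The owned sites form an initial segment of the list of $\sigma^iz$. This segment is empty if $\ell\le\ell_0$, finite if $\ell<\infty$, and the whole list if $\ell=\infty$. Two markers preceded by gaps of length at least $L_k$ are more than $L_k$ apart. Hence each site has at most one owner.

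Define $\Phi:Z'\to(Z^*)'$ by these rules.

1. Keep all markers in place.
2. For each gap $u$ of length different from $\ell_0$, let $d$ be the sequence of digits owned by the marker at its right end. Compute $\Theta(u,d)=(\tilde u,\tilde d)$. Write $\tilde u$ in the gap, and write $\tilde d$ as the digits of the owned sites.
3. Every remaining gap has length $\ell_0$. Keep its digit.

Each gap is written exactly once. Ownership depends only on the marker positions, which are unchanged. So $\Phi$ takes values in $(Z^*)'$, commutes with the shift, and has an inverse given by the same rules with $\Theta^{-1}$.

To prove continuity, let $z^n\to z$ in $Z'$ and fix a coordinate $j$. Since $z$ has infinitely many markers in the future, a finite window of $z$ decides whether a given finite gap is the digit of a site, and of which type $k$. The $2L_k$ coordinates before that site decide whether it has an owner, and where. Thus $\Phi(z^n)_j=\Phi(z)_j$ for large $n$, except possibly in one case. That case is when $z$ has a leftmost marker, at position $i$ say, and $j$ lies in the infinite gap or in a digit owned by that marker.

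In this case $z^n$ also has a marker at $i$ for large $n$. Let $\omega_n,\omega\in\Omega$ be the pairs (gap, owned digits) of that marker in $z^n$ and in $z$. The gap lengths tend to infinity. For each $k$, the marker eventually owns the same sites of types at most $k$ in $z^n$ as in $z$, with the same digits. Since the list owned in $z$ is infinite, $\omega_n\to\omega$. Lemma 5 gives $\Theta\omega_n\to\Theta\omega$, so again $\Phi(z^n)_j=\Phi(z)_j$ for large $n$.

The same argument applies to $\Phi^{-1}$. With Lemma 6 and §4.1, this proves Theorem B. ∎

## 5. Transitivity and sofic shifts

To compose two entropy-conjugacies, we need to know that small sets pull back to small sets.

**Proposition 7.** *Let $(X,f)$ and $Y$ be systems, with $0<h:=h(X)<\infty$. Let $X'\subset X$ be forward-invariant with small complement, and let $\varphi:X'\to Y$ be continuous, injective and equivariant. If $E\subset Y$ and $h(E)<h$, then $h(\varphi^{-1}E)<h$.*

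*Proof.* Choose $s$ with $\max\{h(X\setminus X'),h(E)\}<s<h$, and $\tau\in(0,1)$ with $s(1+\tau)<h$. Put
$$t=\max\{s(1+\tau),\ h-\tau(h-s)\}<h.$$
It suffices to prove $h_{\mathcal U}(\varphi^{-1}E)\le t+\delta$ for every finite open cover $\mathcal U$ of $X$ and every $\delta>0$.

By the definition of topological entropy, there are sets $\mathcal C_m$ of $\mathcal U$-strings of length $m$, each covering $X$, with $\sum_{m\ge0}|\mathcal C_m|e^{-(h+\delta)m}<\infty$. Here $\mathcal C_0$ consists of the empty string. Let $S$ bound both this sum and $\sum_{m\ge0}e^{-\delta m}$. Choose a set $F$ of $\mathcal U$-strings covering $X\setminus X'$ with $S\|F\|_s<1$. Put
$$S'=\sum_{k\ge0}S^{k+1}\|F\|_s^k<\infty.$$

The set $G=X\setminus[F]$ is compact and contained in $X'$. The sets $Y\setminus\varphi(G\setminus U)$, for $U\in\mathcal U$, are open. By injectivity they form a cover $\mathcal V$ of $Y$. For each $V\in\mathcal V$, fix $U(V)\in\mathcal U$ with $G\cap\varphi^{-1}V\subset U(V)$. Given $\varepsilon>0$, cover $E$ by a set $F'$ of $\mathcal V$-strings with $\|F'\|_s<\varepsilon$.

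Let $x\in\varphi^{-1}E$, and choose $v=V_0\cdots V_{n-1}\in F'$ with $\varphi(x)\in[v]$. Parse the orbit of $x$, starting at time $0$. At time $i$, advance one step if $f^ix\in G$. Otherwise choose $w\in F$ with $f^ix\in[w]$, and jump ahead by $|w|$. Stop on first reaching a time $n'\ge n$.

This divides $[0,n')$ into intervals of lengths $m_0,|w_1|,m_1,\dots,|w_k|,m_k$, where the $m_j\ge0$ count single steps. All single steps occur before time $n$. Put $b=\sum_j|w_j|$.

*Case 1: $b\le\tau n'$.* Cover $x$ by the string of length $n'$ that uses $w_j$ on the jumps and $U(V_i)$ at each single step $i$. This string is determined by $v$, the $m_j$ and the $w_j$. Also
$$(t+\delta)n'\ge sn+sb+\delta\sum_jm_j.$$
So the strings arising in this case have total $\|\cdot\|_{t+\delta}$-weight at most $\varepsilon S'$.

*Case 2: $b>\tau n'$.* Cover $x$ by a string $c_0w_1c_1\cdots w_kc_k$ with $c_j\in\mathcal C_{m_j}$. Now
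$$(t+\delta)n'\ge(h+\delta)n'-(h-s)b\ge(h+\delta)\sum_jm_j+sb.$$
So the family of all strings of this form with $b>\tau n'$ has weight at most $S'$. This family does not depend on $\varepsilon$, and we use only members of length $n'\ge n>s^{-1}\log(1/\varepsilon)$. Their weight therefore tends to $0$ with $\varepsilon$.

Letting $\varepsilon\to0$ gives $h_{\mathcal U}(\varphi^{-1}E)\le t+\delta$. ∎

**Proof of Theorem C.** Reflexivity and symmetry are clear. Let $\varphi:X'\to Y'$ and $\psi:Y''\to Z'$ be entropy-conjugacies. The three systems have equal entropy by [Bo]. The set $Y_0=Y'\cap Y''$ is Borel and forward-invariant, with small complement.

Apply Proposition 7 to $\varphi$ and to $\psi^{-1}$, with $E=Y\setminus Y_0$. It shows that the forward-invariant Borel sets $\varphi^{-1}Y_0$ and $\psi Y_0$ have small complements. The map $\psi\varphi$ conjugates them. ∎

**Proof of Corollary D.** The left Fischer cover of an irreducible sofic shift is its minimal left-resolving presentation. It is an irreducible edge shift of the same entropy. It has a synchronizing word, meaning that all paths with this label start at the same vertex [LM, §3.3, with time reversed].

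A point containing this word infinitely often in the future has exactly one preimage. So the covering map is a homeomorphism over the set of such points. The complementary sets, in both the shift and the cover, consist of points whose futures eventually lie in a fixed proper subshift. They are small, because a proper subshift of an irreducible sofic shift has smaller entropy [LM, Corollary 4.4.9]. Thus the shift is entropy-conjugate to its cover. By Theorem C, it remains to treat irreducible SFTs $X,Y$.

Let $\varphi:X'\to Y'$ be an entropy-conjugacy between invariant sets. By (2), it is an isomorphism of the Parry measures. If $N$ is a common multiple of the periods, the ergodic components for $\sigma^N$ are the cyclic classes. So the periods have a common value $p$, and $\varphi$ sends almost every point of a cyclic class $X_0$ into one cyclic class $Y_0$.

The classes are clopen and the measures have full support. Continuity therefore gives $\varphi(X_0\cap X')=Y_0\cap Y'$. This is an entropy-conjugacy between the mixing SFTs $(X_0,\sigma^p)$ and $(Y_0,\sigma^p)$. Conversely, when the periods agree, any such entropy-conjugacy extends to one between $X$ and $Y$ by $\varphi(\sigma^ix)=\sigma^i\varphi(x)$ for $0\le i<p$. Theorem A finishes the proof. ∎
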